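\documentclass{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand\qed{\begin{flushright} {\bf q.e.d.} \end{flushright} }
\newcommand\prf{\noindent {\bf Proof :}}
\newcommand\step[1]{\medskip\noindent{\em #1.}}

\newcommand\bits{\{0,1\}}
\newcommand\ff{{\mathbb F}}
\newcommand\sd{{\mathrm{SD}}}
\newcommand\val{{\mathrm{val}}}
\newcommand\gen{{\mathbf{Gen}}}
\newcommand\rec{{\mathbf{Rec}}}
\newcommand\sel{{\mathbf{Sel}}}
\newcommand\pred{{\mathrm{Pred}}}
\newcommand\tests{{\mathcal T}}

\begin{document}

\title{A strong time hierarchy for sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For any reals $1\le a<b$ we define a family of distributions on $\bits^n$ that can be
sampled in time $O(n^b)$ and whose statistical distance from every family samplable in
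time $O(n^a)$ is at least $1-n^{-\Omega(1)}$ for infinitely many $n$. Distance tending
to $1$ was known for quasi-polynomial time bounds but not for polynomial ones. We also
show that on a domain of any p-time computable size $K(n)$ a p-time sampler can achieve
distance $1-1/K(n)-n^{-k}$ from all samplers running in time $O(n^k)$. Watson proved
this for constant $K$.

Both results rest on an unconditional p-time algorithm that, for infinitely many $n$,
finds canonical estimates of polynomially many acceptance probabilities. It also yields
a pseudodeterministic generator with logarithmic seed that fools
$\mathrm{DTIME}(n^k)$ infinitely often.
\end{abstract}

\section{Introduction}

We study how far a distribution can get from everything that can be sampled in less
time. A {\em sampler} is a probabilistic multitape Turing machine $F$ with input $1^n$.
Its output distribution is denoted $F_n$, and $\sd$ denotes the statistical distance.
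The strong form of the time hierarchy for sampling is this statement:
\begin{itemize}
\item {\em For every $k$ there is a p-time sampler $D$ with values in $\bits^n$ such
that $\limsup_n \sd(D_n,F_n)=1$ for every sampler $F$ running in time $O(n^k)$.}
\end{itemize}
Watson \cite{Wat} achieved distance $1-1/K-n^{-k}$ on a domain of any constant size
$K$. This gives $1-\epsilon$ in place of $1$ in the statement above, for a sampler
whose running time has an exponent depending on $\epsilon$. Itsykson, Knop and Sokolov
\cite{IKS} connected the strong form with a question in average-case complexity: can a
language be easy on all quickly samplable distributions and hard on one that takes
longer to sample? They got an affirmative answer for the quasi-polynomial bounds
$n^{\log^a n}$ and $n^{\log^b n}$, $0<a<b$. These results leave the polynomial case
open.\footnote{For restricted models, such as low-degree polynomial maps, see the
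recent \cite{BKMO,Zho}.}

We prove the statement, in two sharper forms.
\begin{enumerate}
\item Watson's bound $1-1/K-n^{-k}$ holds for every p-time computable domain size
$K=K(n)\geq 2$ (Theorem \ref{optimal}). Note that no distribution is further than
$1-1/K$ from the uniform one.

\item For any $1\le a<b$, time $O(n^b)$ suffices for distance $1-n^{-\Omega(1)}$ from
time $O(n^a)$ (Theorem \ref{close}). This answers the average-case question for every
such pair of polynomial bounds (Corollary \ref{average}).
\end{enumerate}
As in the earlier results, the lower bounds hold for infinitely many $n$.

At these lengths our samplers are pseudodeterministic in the sense of \cite{GG}: with
high probability they output one fixed string, and this string is unlikely under the
faster sampler. Chen, Lu, Oliveira, Ren and Santhanam \cite{CLORS} showed how to find
in this way, in p-time and infinitely often, an element of any dense set decidable in
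deterministic p-time. We use their iterated win-win argument. However, no deterministic
p-time test for being unlikely is known, and so the construction cannot tell which of
several candidate generators works. We give each candidate its own input length, which
turns the sequence of lengths in \cite{CLORS} into a tree. Trees of input lengths occur
already in \cite{Wat}, and advice is stored in the input length in \cite{GST}.

The construction has two more consequences. Lu, Oliveira and Santhanam
\cite[Thm.1]{LOS} gave a p-time pseudodeterministic generator, with one bit of advice
and seed length $n^\epsilon$, that fools $\mathrm{DTIME}(n^k)$ infinitely often. We
reduce the seed length to $O(\log n)$.\footnote{Their generator also fools samplable
distributions of circuits. We do not claim this for ours.} Lu, Oliveira, Ren and
Santhanam \cite{LORS} find unlikely strings pseudodeterministically for samplers that
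use few random bits, and Theorem \ref{light} finds them for all p-time samplers. Outside
an infinite set of lengths our algorithm may waver between its canonical output and a
failure symbol, so we do not get a hierarchy for $\mathrm{BPTIME}$ without advice.

Standard material on probabilistic computation is used without further comment; see
\cite{AB}. Logarithms are binary.

\section{Programs and generators}

A {\em program} of {\em width} $w\geq 1$ is a sequence of gates, each computing a
function $\bits^w\rightarrow\bits$, together with a list of output gates. The first $w$
gates are the variables $x_1,\dots,x_w$. Every other gate is a constant, the NAND of two
earlier gates, or a {\em projection} $g[x_i:=0]$ or $g[x_i:=1]$ of an earlier gate $g$.
The {\em size} is the number of gates plus the number of outputs. The {\em value}
$\val(\Pi)$ of a program $\Pi$ is its output on the all-zero assignment. For size $d$ it
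can be computed in time $2^{O(w)}d^{O(1)}$ by tabulating all gates.

A Boolean circuit $T$ with $M$ inputs {\em distinguishes} a program $G$ with $M$ outputs
if, for uniform $x$ and $r$,
$$
|\Pr_x[T(G(x))=1]-\Pr_r[T(r)=1]|\ \geq\ 1/M\ .
$$

\begin{lemma}\label{reconstruct}
There are an integer $c\geq 6$, a deterministic p-time algorithm $\gen$ and a
probabilistic p-time algorithm $\rec$ with the following properties. Let $\Pi$ be a
program of width $w$ and size $d$, let $M\geq\max(d,c)$ be a power of $2$, and let
$\tests$ be a non-empty list of at most $M$ circuits with $M$ inputs.
\begin{enumerate}
\item $\gen(\Pi,1^M)$ is a non-empty list of at most $(d+\log M)^c$ programs, each with
$M$ outputs, width $\le c(w+\log M)$ and size $\le M^c$.

\item With probability $\geq 1-2^{-M}$, $\rec(\Pi,1^M,\tests)$ is $\val(\Pi)$ or the
failure symbol $\bot$.

\item If every program in $\gen(\Pi,1^M)$ is distinguished by some circuit in $\tests$,
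then $\rec(\Pi,1^M,\tests)=\val(\Pi)$ with probability $\geq 1-2^{-M}$.
\end{enumerate}
\end{lemma}

The lemma is a variant of \cite[Thm.3.1]{CLORS}. That theorem is about hitting sets and
we need distinguishers, so we give a full proof. Its ingredients are known. A
computation is learned polynomial by polynomial as in \cite{TV,CT}, the generators of
type (a) below and the two interleaved curves are those of Shaltiel and Umans \cite{SU},
and the use of a Blum--Micali generator \cite{BM} to obtain discrete logarithms is from
\cite{CLORS}. We shall use three published facts.

\begin{itemize}
\item[(F1)] (Shoup \cite{Sho90,Sho92}) In deterministic time $J^{O(1)}$ one can
construct the field with $2^J$ elements and a list of its non-zero elements that
contains a generator of the multiplicative group.

\item[(F2)] (Sudan \cite{Sud}, Guruswami and Sudan \cite{GS}) Given a set of at most $N$
pairs of elements of a field of size $q$, and $e\geq 1$ and $h\geq 2\sqrt{eN}$, there are
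at most $2N/h$ polynomials of degree $\le e$ whose graph contains at least $h$ of the
pairs. They can be listed in time polynomial in $N$ and $q$.

\item[(F3)] (Goldreich and Levin \cite{GL}) Given $\theta>0$ and an oracle for
$f:\bits^J\rightarrow\bits$, a probabilistic algorithm running in time
$(J/\theta)^{O(1)}$ outputs a list such that each $v$ with
$\Pr_z[f(z)=\langle v,z\rangle]\geq 1/2+\theta$ is in it with probability $\geq 1/2$.
Here $\langle\cdot,\cdot\rangle$ is the inner product modulo $2$.
\end{itemize}

\noindent
{\bf Proof of Lemma \ref{reconstruct}:}

The constant $c$ is chosen last, so we may assume that $M$ is large. Put
$$
\eta:=\log M,\quad q:=M^{16},\quad m:=\lceil w/\eta\rceil,\quad J:=16\eta m,\quad
\Delta:=2M^2\ .
$$
Then $m\le M$ and $J\le 16(w+\eta)\le 32M$.

Apply (F1). By linear algebra find the subfield $\ff=\{x\mid x^q=x\}$, a basis of $\ff$
over the two-element field and a basis of the whole field over $\ff$. This identifies
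$\ff$ with $\bits^{16\eta}$, and the whole field with $\ff^m$ and with $\bits^J$.
Multiplication by the listed elements gives a list $\mathcal A$ of $J^{O(1)}$ invertible
$m\times m$ matrices over $\ff$. At least one $A\in\mathcal A$ is {\em primitive}: it
permutes the $Q:=2^J-1$ non-zero vectors in a single cycle.

\step{Step 1: the polynomials}
Identify $\bits^\eta$ with the set $H\subseteq\ff$ of elements whose last $15\eta$ bits
are zero. Adding dummy variables, view each gate $g$ of $\Pi$ as a function on $H^m$.
Let $\hat g$ be the unique polynomial on $\ff^m$ of degree $<M$ in each coordinate that
extends $g$. Let $L_h$, for $h\in H$, be the Lagrange basis polynomials of $H$, and let
$v[i:=h]$ be the vector $v$ with the $i$-th coordinate replaced by $h$.

If $g$ is a variable or a constant then $\hat g$ depends on at most one coordinate and
is computed by interpolation. If $g$ is a projection of $f$ that sets a bit of the
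$i$-th coordinate, and $h'$ denotes $h$ with this bit so set, then
$$
\hat g(v)=\sum_{h\in H}L_h(v_i)\,\hat f(v[i:=h'])\ .
$$
If $g$ is the NAND of $f_1$ and $f_2$ then $\hat g=g^{(m)}$, where
$$
g^{(0)}:=1-\hat f_1\hat f_2\ ,\qquad
g^{(i)}(v):=\sum_{h\in H}L_h(v_i)\,g^{(i-1)}(v[i:=h])\ .
$$
Listing all these polynomials in the order of their definition we get a sequence
$\mathcal P$ of at most $d(m+1)$ polynomials of total degree $\le\Delta$ such that:
\begin{itemize}
\item[$(*)$] For $P\in\mathcal P$ the value $P(v)$ is computed in time $M^{O(1)}$ from
$v$ and from at most $M$ values of earlier polynomials. Each is taken at $v$ or at some
$v[i:=h]$, where the choice of the polynomial, $i$ and $h$ does not depend on $v$.
\end{itemize}
The bits of $\val(\Pi)$ are the values $\hat g(0)$ for the output gates $g$.

\step{Step 2: the generators}
For $\varphi$ mapping $\ff^m$ to strings of a fixed length and for
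$\sigma:\ff^m\rightarrow\ff^m$ put
$$
G_{\varphi,\sigma}(v,z):=\big(\langle\varphi(\sigma^i(v)),z\rangle\big)_{0\le i<M}\ .
$$
Fix a non-zero $v_0\in\ff^m$. Let $\pi_A(0):=0$, and for $v\neq 0$ let
$\pi_A(v):=A^iv_0$, where $i\in\{1,\dots,Q\}$ has binary expansion $v$. For primitive
$A$ the map $\pi_A$ is a permutation. Algorithm $\gen$ outputs, for every
$A\in\mathcal A$, programs for the following $G_{\varphi,\sigma}$:
\begin{enumerate}
\item[(a)] $\varphi=P$ and $\sigma=A^{-2^j}$, for all $P\in\mathcal P$ and $0\le j<J$,
\item[(b)] $\varphi$ the identity and $\sigma=\pi_A$.
\end{enumerate}
The programs use variables $v$, $z$ and $J$ auxiliary variables $v'$. The maps
$\sigma^i$, $i<M$, have ordinary circuits of size $M^{O(1)}$. By $(*)$ the bits of all
$P(v')$ are gates of a program of size $M^{O(1)}$ in the variables $v'$ alone, because
replacing a coordinate by a constant is a sequence of projections. For such a gate $g$
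we have
$$
g(\sigma^i(v))\ =\ \exists v'\,\big(v'=\sigma^i(v)\wedge g(v')\big)\ ,
$$
and a Boolean quantifier is a disjunction of two projections. Hence the size is
$M^{O(1)}$ and the width is at most $3J$. The outputs do not depend on $v'$. There are at
most $|\mathcal A|(d(m+1)J+1)$ programs, and item 1 follows.

\medskip

In Steps 3 and 4 we describe procedures that run in p-time for any $A$ and $\tests$. We
analyze them assuming that $A$ is primitive and that the hypothesis of item 3 holds.

\step{Step 3: prediction}
A {\em random predictor} is obtained by choosing uniformly $T\in\tests$, a position
$0\le i<M$ and bits $s,r_0,\dots,r_i$, and putting
$$
\pred(b_1,\dots,b_{M-1}):=T(r_0,\dots,r_i,b_1,\dots,b_{M-1-i})\oplus r_i\oplus s\ .
$$
Let $(\varphi,\sigma)$ be of type (a) or (b). We claim that with probability at least
$\beta:=1/(2M^3)$ over $\pred$ and a uniform $v$,
\begin{equation}\label{predict}
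\Pr_z\Big[\pred\Big(\big(\langle\varphi(\sigma^l(v)),z\rangle\big)_{1\le l<M}\Big)
=\langle\varphi(v),z\rangle\Big]\ \geq\ \frac12+\frac1{2M^2}\ .
\end{equation}
Indeed, let $T$ distinguish $G_{\varphi,\sigma}$ and let $p_i$ be its acceptance
probability when the first $i$ output bits are replaced by random ones. As $\sigma$ is a
permutation, $\sigma^i(v)$ is uniform. So for fixed $T,s,i$ the left side of
(\ref{predict}) has expectation $1/2\pm(p_i-p_{i+1})$, with the sign determined by $s$.
For the right $s$ the average over $i$ is at least $1/2+M^{-2}$, and then
(\ref{predict}) holds with probability at least $M^{-2}$. The right $T$ and $s$ are
chosen with probability at least $1/(2M)$.

Consider type (b). Given $u=\pi_A(v)$ we can compute the prediction in (\ref{predict})
for any $z$. Thus (F3) inverts $\pi_A$ on a uniform $u$ with probability $\geq\beta/2$,
and on a uniform non-zero $u$ with probability $\geq\beta/4$. The answer can be checked.
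Given any $u\neq0$, apply this to $A^ru$ for $M^4$ independent uniform $r$ modulo $Q$.
Except with probability $2^{-\Omega(M)}$ we find the {\em logarithm} of $u$, that is, the
$i$ modulo $Q$ with $A^iv_0=u$.

Consider type (a). Given $\pred$ and the values $P(\sigma^l(v))$ for $1\le l<M$, call
$y\in\ff$ a {\em candidate} for $P(v)$ if (\ref{predict}) holds with $y$ in place of
$\varphi(v)$. By Parseval's identity there are at most $M^4$ candidates, and they are
found by exhaustive search. For uniform $v$ they include $P(v)$ with probability
$\geq\beta$.

\step{Step 4: learning one polynomial}
Suppose we have an oracle for $P\in\mathcal P$. Choose uniformly distinct
$t_0,\dots,t_J\in\ff$ and, independently, a curve $C_1:\ff\rightarrow\ff^m$ of degree
$\le J$. Let $C_2$ be the curve of degree $\le J$ given by
$$
C_2(t_j)=A^{2^j}C_1(t_j)\ \mbox{ for } j<J\ ,\qquad C_2(t_J)=C_1(t_J)\ .
$$
For fixed $t_0,\dots,t_J$ the map $C_1\mapsto C_2$ is a bijection. Hence each of the two
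curves, taken alone, is uniform and independent of $(t_0,\dots,t_J)$. For $b=1,2$ the
polynomials $R_{b,i}(t):=P(A^iC_b(t))$ have degree at most $\Delta J\le 64M^3$ and
satisfy
\begin{equation}\label{meet}
R_{1,i}(t_j)=R_{2,i-2^j}(t_j)\ \mbox{ for } j<J\ ,\qquad R_{2,i}(t_J)=R_{1,i}(t_J)\ .
\end{equation}

A {\em $j$-move} receives $R_{b,i-l2^j}$ for $b=1,2$ and $1\le l<M$. It computes first
$R_{1,i}$ and then $R_{2,i}$, each as follows.
\begin{enumerate}
\item For every $t\in\ff$ use a fresh random predictor to find the candidates for
$P(A^iC_b(t))$, with $\sigma=A^{-2^j}$. The values needed are $R_{b,i-l2^j}(t)$.

\item By (F2) list the polynomials of degree $\le\Delta J$ whose value at $t$ is a
candidate for at least $\beta q/2=M^{13}/4$ points $t$. There are at most $M^{20}$
pairs, so (F2) applies and the list has at most $8M^7$ members.

\item Output the first member that takes the value prescribed by (\ref{meet}), at $t_j$
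if $b=1$ and at $t_J$ if $b=2$. If there is none, output $0$.
\end{enumerate}
Fix $i,j,b$ and suppose that this procedure is always fed the true polynomials. The
points $A^iC_b(t)$, $t\in\ff$, are uniform and pairwise independent. By Chebyshev's
inequality $R_{b,i}$ is missing from the list with probability at most $4/(\beta q)$.
The list depends only on $C_b$ and on the predictors, so the point used in item 3 is
uniform and independent of it. Thus some wrong member agrees with $R_{b,i}$ at that
point with probability at most $8M^7\Delta J/q$. The total error is $O(M^{-6})$.

Use the oracle to interpolate $R_{b,l}$ for $b=1,2$ and $0\le l<M$. From these we reach
any $0\le i<Q$ in rounds $j=0,\dots,J-1$. At the start of round $j$ we have the
polynomials with indices
$$
(i\bmod 2^j)+l2^j\ ,\qquad 0\le l<M\ .
$$
By $M$ successive $j$-moves we extend the range to $0\le l<2M$, and this includes all
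indices needed at the start of round $j+1$. After the last round we have $R_{1,i}$. The
first wrong polynomial in this process, if there is one, is computed from true inputs.
So for every fixed $i$ the process errs with probability $2MJ\cdot O(M^{-6})=O(M^{-4})$.

To compute $P(u)$, take the logarithms of $u$ and of $C_1(0)$, find $0\le i<Q$ with
$A^iC_1(0)=u$, and output $R_{1,i}(0)$. If one of the two vectors is zero or a logarithm
is not found, output $0$. For uniform $u$ each of the two vectors is zero with
probability $2^{-J}$. For any fixed $t_0,\dots,t_J$ and $C_1$ with $C_1(0)\neq0$, a
uniform non-zero $u$ gives a uniform $i$. Hence the error probability over $u$ and all
random choices is $O(M^{-4})$.

The oracle queries do not depend on $u$. Fixing the random choices and the oracle
answers we get an oracle-free circuit $E$. By Markov's inequality, with probability
$\geq1/2$ it differs from $P$ on at most a fraction $M^{-3}$ of $\ff^m$.

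\step{Step 5: the algorithm $\rec$}
We construct exact circuits for the polynomials $P\in\mathcal P$, one after another. By
$(*)$ the earlier circuits provide an oracle for $P$. Run Step 4 independently $3M$
times for each $A\in\mathcal A$, and compare each resulting circuit with $P$ at $M^8$
random points. Keep the first circuit $E$ that differs on at most a fraction $2M^{-3}$ of
them. If there is none, stop and output $\bot$.

By Hoeffding's inequality all these estimates are accurate to within $M^{-3}$, except
with probability $2^{-\Omega(M^2)}$. If they are, then for any $\tests$ a circuit that is
kept has error at most $3M^{-3}$. Under the hypothesis of item 3 some circuit is kept,
except with an additional probability $2^{-3M}$.

To correct $E$ at $u$, choose a uniform $u'\in\ff^m$, evaluate $E$ at $u+tu'$ for
$\Delta+1$ fixed non-zero $t$, and interpolate to $t=0$. This gives $P(u)$ except with
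probability $3M^{-3}(\Delta+1)<1/4$. Take the majority over $M^2$ independent choices of
$u'$ and wire these choices in. As $|\ff^m|\le2^{32M}$, the resulting circuit computes
$P$ everywhere except with probability $2^{-\Omega(M^2)}$.

This circuit contains some values of the earlier circuits but not the circuits
themselves. Its size is therefore bounded by a fixed polynomial in $M$ and the total
size of $\tests$, and $\rec$ runs in p-time. At the end $\rec$ outputs $\hat g(0)$ for the
output gates $g$. Summed over at most $M(M+1)$ polynomials, the exceptional
probabilities are below $2^{-M}$. This proves items 2 and 3.

\qed

\section{The construction}

From now on $n\geq2$. Let $\ell(n)$ be computable from $1^n$ in p-time, with
$1\le\ell(n)\le n^k$ for an integer $k\geq 1$. Let $\rho_n$ be a rational-valued
pseudometric on $\bits^{\ell(n)}$, computable in p-time from $1^n$ and its two
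arguments. We call the family {\em concentrated around} points $z_n$ if
\begin{equation}\label{concentrated}
\Pr_x[\rho_n(x,z_n)\le1]\ \geq\ 2/3
\end{equation}
for all large $n$. The points $z_n$ need not be efficiently computable.

\begin{theorem}\label{canonical}
Let $\rho_n$ be concentrated around $z_n$. There are a probabilistic p-time algorithm
$B$, strings $y_n\in\bits^{\ell(n)}$, a set $I$ and a function $\nu(n)<n$ computable from
$1^n$ in p-time such that:
\begin{enumerate}
\item for all $n$, $B(1^n)\in\{y_n,\bot\}$ with probability $\geq1-2^{-n}$,

\item for $n\in I$, $\rho_n(y_n,z_n)\le9$ and $B(1^n)=y_n$ with probability
$\geq1-2^{-n}$,

\item $\nu$ takes each of the values $0,1,2,\dots$ infinitely often on $I$.
\end{enumerate}
\end{theorem}

We first need a way to pick a point near $z_n$ without knowing $z_n$. We use the
majority rule of Nemirovsky and Yudin \cite{NY}. For a program $G$ with at least
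$\ell(n)$ outputs let $G(s)$ denote its first $\ell(n)$ output bits. Call $G$
{\em good for $n$} if $\rho_n(G(s),z_n)\le3$ for more than half of all assignments $s$.

\begin{lemma}\label{select}
From $1^n$ and $G$ one can construct in p-time a program $\sel_n(G)$ with $\ell(n)$
outputs and twice the width of $G$ such that, if $G$ is good for $n$, then
$\rho_n(\val(\sel_n(G)),z_n)\le9$.
\end{lemma}

\prf

Call $s$ {\em central} if $\rho_n(G(s),G(s'))\le6$ for more than half of all $s'$. Let
$G$ be good. Every $s$ with $\rho_n(G(s),z_n)\le3$ is then central. If $s$ is central,
some $G(s')$ is within $6$ of $G(s)$ and within $3$ of $z_n$. So it suffices to output
$G(s)$ for the lexicographically first central $s$.

Take two copies of $G$ on disjoint variables $s,s'$ and append a circuit testing
$\rho_n(G(s),G(s'))\le6$. View its output as a binary number $X$ with $|s|+1$ digits.
For each variable $x$ of $s'$ in turn replace $X$ by $X[x:=0]+X[x:=1]$. Comparing the
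result with $2^{|s|-1}$ gives a gate $f$ saying that $s$ is central. Now go through the
variables $x$ of $s$ from the last to the first. Each time replace the tuple of gates
$(f,G)$ by a tuple equal to $(f,G)[x:=0]$ where $f[x:=0]=1$, and to $(f,G)[x:=1]$
elsewhere. The final tuple gives the required output.

\qed

\noindent
{\bf Proof of Theorem \ref{canonical}:}

Let $c$ be the constant from Lemma \ref{reconstruct}. Fix an integer $\gamma\geq1$ such
that $\sel_n(G)$ has size $\le n^\gamma$ whenever $G$ has size $\le(2(2n)^k)^c$. Put
$$
\alpha:=c\gamma+4c\ ,\qquad\Lambda:=4c(2k+1)+1\ ,
$$
and let $M(p)$ be the least power of $2$ that is $\geq(2p^\alpha)^k$. Fix $n_0\geq c$ so
that (\ref{concentrated}) holds for $n\geq n_0$ and so that for $p\geq n_0$
\begin{equation}\label{large}
(p^\gamma+\log M(p))^c\le p^{\alpha-3}\qquad\mbox{and}\qquad
p^\alpha3^{-3p}\le2^{-p-1}\ .
\end{equation}
Define programs $\Pi_n$ by recursion on $n$:
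\begin{enumerate}
\item Put $p:=\lfloor n^{1/\alpha}\rfloor$ and $i:=n-p^\alpha$.
\begin{itemize}
\item If $p<n_0$ or $i=0$, go to 3.
\item In all other cases go to 2.
\end{itemize}

\item Construct $\Pi_p$ and let $G_1,\dots,G_L$ be the list $\gen(\Pi_p,1^{M(p)})$.
\begin{itemize}
\item If $i\le L$, put $\Pi_n:=\sel_n(G_i)$ and stop. We call $n$ a {\em child} of $p$.
\item If $i>L$, go to 3.
\end{itemize}

\item Put $\Pi_n:=\sel_n(\mathrm{Id})$, where $\mathrm{Id}$ is the program that outputs
its $\ell(n)$ variables. We call $n$ a {\em root}.
\end{enumerate}

By induction $\Pi_n$ has size $\le n^\gamma$. For roots this is clear. In item 2 the size
of $\Pi_p$ is at most $p^\gamma\le M(p)$, so Lemma \ref{reconstruct} applies and $G_i$ has
size at most $M(p)^c\le(2(2n)^k)^c$. Moreover $L\le p^{\alpha-3}$ by (\ref{large}). Thus
the children of any $p\geq n_0$ are exactly $p^\alpha+1,\dots,p^\alpha+L$. They are at most
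$2p^\alpha$, so $G_i$ has enough outputs. The recursion has depth at most $\log n$, and
$\Pi_n$ is constructed from $1^n$ in p-time.

Put $y_n:=\val(\Pi_n)$ and let $w(n)$ be the width of $\Pi_n$. Algorithm $B$ on input
$1^n$ works as follows:
\begin{enumerate}
\item Construct $\Pi_n$. If $n<n_0$ or $w(n)\le\Lambda\log n$, compute $y_n$ by
tabulation, output it and stop.

\item For every child $n'$ of $n$ choose $3n$ uniform points $x\in\bits^{\ell(n')}$. For
each of them put into $\tests$ a circuit that accepts $r\in\bits^{M(n)}$ iff the first
$\ell(n')$ bits of $r$ are at $\rho_{n'}$-distance $\le2$ from $x$.

\item Output $\rec(\Pi_n,1^{M(n)},\tests)$.
\end{enumerate}
We have $1\le|\tests|\le3n^{\alpha-2}\le M(n)$. The algorithm runs in p-time, and item 1 of
the theorem follows from item 2 of Lemma \ref{reconstruct}.

Call $n\geq n_0$ {\em correct} if $\rho_n(y_n,z_n)\le9$. Let $I$ be the set of all correct
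$n$ that satisfy $w(n)\le\Lambda\log n$ or have no correct child.

To verify item 2 we only have to consider $n\in I$ with no correct child. By
(\ref{concentrated}) and (\ref{large}), except with probability $2^{-n-1}$ algorithm $B$
chooses for every child $n'=n^\alpha+i$ some $x$ with $\rho_{n'}(x,z_{n'})\le1$. The circuit
for this $x$ accepts all points within $1$ of $z_{n'}$, so it accepts a uniform string with
probability $\geq2/3$. It accepts only points within $3$ of $z_{n'}$. As $n'$ is not
correct, $G_i$ is not good for $n'$ by Lemma \ref{select}, so the circuit accepts the output
of $G_i$ with probability $\le1/2$. Hence every $G_i$ is distinguished, and by item 3 of
Lemma \ref{reconstruct} algorithm $B$ outputs $y_n$ with probability
$\geq1-2^{-n-1}-2^{-M(n)}\geq1-2^{-n}$.

Next we show that every root $n\geq n_0$ is in $I$ or has a descendant in $I$. The root is
correct, because $\mathrm{Id}$ is good for it by (\ref{concentrated}). If the claim fails
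for it, there is an infinite sequence of correct numbers outside $I$, each a child of the
previous one. For a child $n'$ of $n$ we have
$$
w(n')\le2c\,(w(n)+\log M(n))\ ,
$$
as well as $\log M(n)\le(2k+1)\log n'$ and $\log n'\geq4c\log n$. Therefore
$$
\frac{w(n')}{\log n'}\ \le\ \frac12\cdot\frac{w(n)}{\log n}+2c(2k+1)\ .
$$
So the ratio eventually drops below $\Lambda$ and the sequence enters $I$, a contradiction.

Finally, passing repeatedly from a child to its parent leads from any $n$ to a unique root
$r(n)$, computable in p-time. Let $\nu(n)$ be the exponent of $2$ in
$\lfloor r(n)^{1/\alpha}\rfloor$. All $\alpha$-th powers are roots, and so item 3 follows
from the previous paragraph.

\qed

\begin{corollary}\label{sample}
Let $k\geq1$ be an integer and let $V(1^n,u,r)$ be a p-time predicate, where
$0\le u<n^k$ and $r\in\bits^{n^k}$. There are $B$, $I$ and $\nu$ as in Theorem
\ref{canonical} such that the canonical output of $B(1^n)$ is a list $S_n$ of strings
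from $\bits^{n^k}$, and for all $n\in I$ and all $u$
$$
\big|\Pr_{r\in S_n}[V(1^n,u,r)]-\Pr_{r\in\bits^{n^k}}[V(1^n,u,r)]\big|\ \le\ n^{-k}\ .
$$
\end{corollary}

\prf

Let $N$ be the least power of $2$ that is $\geq n^{2k+1}$, and view strings of length
$Nn^k$ as lists of $N$ strings. Let $S(u)$ be the fraction of entries $r$ of $S$ that
satisfy $V(1^n,u,r)$, and put
$$
\rho_n(S,S'):=10n^k\max_u|S(u)-S'(u)|\ .
$$
By Hoeffding's inequality, except with probability $2n^ke^{-n/200}$ a random list has all
$S(u)$ within $n^{-k}/20$ of the true probabilities. For large $n$ let $z_n$ be any such
list. Then (\ref{concentrated}) holds, and a list within distance $9$ of $z_n$ has error at
most $(9/10+1/20)n^{-k}$.

\qed

For example, let $V$ say that the $u$-th deterministic machine accepts the first $n$ bits of
$r$ within $n^{k+1}$ steps. Mapping $i$ to the first $n$ bits of the $i$-th entry of $S_n$ we
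get a generator with seed length $\log N=O(\log n)$. It fools every language in
$\mathrm{DTIME}(n^k)$ with error $n^{-k}$ at all large $n\in I$. With one bit of advice, saying
whether $n\in I$, it is pseudodeterministic at all lengths (output $0^n$ if $n\notin I$). This
is the improvement of \cite[Thm.1]{LOS} mentioned in the introduction.

\section{The hierarchy}

Fix an enumeration $F^0,F^1,\dots$ of all samplers such that $t$ steps of $F^e(1^n)$ with given
random bits can be simulated in time polynomial in $e$, $n$ and $t$. We use the bound
$\sd(D_n,F_n)\geq D_n(y)-F_n(y)$, valid for every $y$.

\begin{theorem}\label{optimal}
Let $k\geq1$ be an integer and let $K(n)\geq2$ be computable in binary from $1^n$ in p-time.
There is a p-time sampler $D$ with values in $\{0,\dots,K(n)-1\}$ such that for every sampler
$F$ running in time $O(n^k)$ and for infinitely many $n$
$$
\sd(D_n,F_n)\ \geq\ 1-\frac1{K(n)}-\frac1{n^k}\ .
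$$
\end{theorem}

\prf

Put $K'(n):=\min(K(n),n^{k+1})$. Apply Corollary \ref{sample} with exponent $k+2$. Here $u$ codes
a pair $e<n$, $y<n^{k+1}$, and $V$ says that $F^e(1^n)$ with random bits $r$ halts within
$n^{k+1}$ steps with output $y$. Note that $\sum_yS(e,y)\le1$ for any list $S$ and any $e$.
Define $D$ as follows:
\begin{enumerate}
\item Run $B(1^n)$. If the result is not a list $S$ of the right format, output $0$.

\item Otherwise output the first $y<K'(n)$ with $S(\nu(n),y)\le1/K'(n)$.
\end{enumerate}
Let $F=F^e$ run in time $O(n^k)$. There are infinitely many $n\in I$ with $\nu(n)=e$. For such
$n$ let $y$ be the output determined by $S_n$. Then $D_n(y)\geq1-2^{-n}$ and, if $n$ is large,
$$
F_n(y)\ \le\ \frac1{K'(n)}+n^{-k-2}\ \le\ \frac1{K(n)}+n^{-k-1}+n^{-k-2}\ .
$$
The bound follows.

\qed

The case $K(n)=2^n$ is the statement from the introduction. If we do not insist on the term
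$1/K(n)$, one short string defeats all fast samplers at once.

\begin{theorem}\label{light}
For every integer $k\geq1$ there are a p-time sampler $D$, an infinite set $I$ and strings $y_n$
of length $\lceil(k+2)\log n\rceil$, $n\in I$, with the following properties. For $n\in I$ we have
$D_n(y_n)\geq1-2^{-n}$. For every sampler $F$ running in time $O(n^k)$ and all large $n\in I$,
the output of $F(1^n)$ begins with $y_n$ with probability at most $n^{-k}$.
\end{theorem}

\prf

Apply Corollary \ref{sample} with exponent $k+4$. Now $u$ codes $e<n$ and a string $y$ of the
stated length, and $V$ says that $F^e(1^n)$ halts within $n^{k+1}$ steps with an output beginning
with $y$. For any list $S$ some $y$ satisfies $\sum_{e<n}S(e,y)\le n^{-k-1}$. Let $D$ output the
first such $y$ for the list produced by $B$ (and the empty string if there is no list), and let
$y_n$ be the first such $y$ for $S_n$. For large $n\in I$ the probability in question is at most
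$n^{-k-1}+n^{-k-4}\le n^{-k}$.

\qed

\section{Down to close time bounds}

The samplers above run in time $n^C$ with $C$ much larger than $k$. The usual padding argument
does not close this gap. It chains several simulations together, and a chain of simulations
that each have error close to $1$ gives no information. Instead we move to an input length that
encodes an optimal description of the unlikely string.

\begin{theorem}\label{close}
Let $1\le a<b$ be reals. There are $\epsilon>0$, a sampler $D$ with values in $\bits^n$ running
in time $O(n^b)$, an infinite set $I$ and strings $y_n\in\bits^n$, $n\in I$, such that:
\begin{enumerate}
\item $D_n(y_n)\geq1-1/n$ for all $n\in I$,

\item for every sampler $F$ running in time $O(n^a)$, $F_n(y_n)\le n^{-\epsilon}$ for all large
$n\in I$.
\end{enumerate}
In particular, $\sd(D_n,F_n)\geq1-n^{-1}-n^{-\epsilon}$ for all large $n\in I$.
\end{theorem}

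By the simulation of Hennie and Stearns \cite{HS} there is a probabilistic machine $U$ with the
following property. Every probabilistic machine $W$ has a code $\pi$ such that $U(\pi x)$ has the
same output distribution as $W(x)$, and runs in $O(t\log t)$ steps if $W(x)$ runs in
$t\geq|x|+2$ steps. The implied constant depends on $W$. For natural numbers $s,t$, an
{\em $(s,t)$-description} of $y$ is a string $p$ of length $\le s$ such that, with probability
$\geq2/3$, $U(p)$ halts within $2^t$ steps with output $y$.

\begin{lemma}\label{gap}
For every integer $h\geq1$ there is an integer $C\geq1$ such that for infinitely many $m$ some
string of length $\le Cm$ has a $(2m,Cm)$-description but no $(hm,hm)$-description.
\end{lemma}

\prf

Let $m:=\lceil\log n\rceil$. Consider the sampler that chooses a uniform string of length $hm+1$,
parses it (unless it is all zeros) as $0\dots01p$, and runs $U(p)$ for $2^{hm}$ steps. It runs in
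time $O(n^{h+1})$. It outputs each string that has an $(hm,hm)$-description with probability at
least $2^{-hm}/3$, and this exceeds $n^{-h-1}$ for large $n$. Hence for large $n\in I$ the string
$y_n$ from Theorem \ref{light} with $k=h+1$ has no such description. On the other hand, $y_n$ has
length $O(m)$ and is computed from the binary expansion of $n$ in probabilistic time $2^{O(m)}$.

\qed

\noindent
{\bf Proof of Theorem \ref{close}:}

Fix a rational $b'$ with $a<b'<b$ and an integer $h\geq4b$. Take $C$ from Lemma \ref{gap} and a
rational $\theta>0$ such that
\begin{equation}\label{slack}
a+(2C+1)\theta<b'\ .
\end{equation}
Define $D$ on input $1^n$ as follows:
\begin{enumerate}
\item Let $p$ be the part of the binary expansion of $n$ that follows the second digit $1$ (empty
if there is no second $1$).

\item Run $U(p)$ for $\lceil n^{b'}\rceil$ steps, independently $\lceil\log n\rceil^2$ times.

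\item Take the string output by a majority of the runs (empty if there is none), cut it or pad it
with zeros to length $n$, and output it.
\end{enumerate}
This takes time $n^{b'}(\log n)^{O(1)}=O(n^b)$.

Let $m$ be large and let $y$ be a string provided for it by Lemma \ref{gap}. Choose $s$, $t$ and
an $(s,t)$-description $p$ of $y$ so that $Cs+t$ is minimal. Then $Cs+t\le3Cm$. Hence
$s\le3m\le hm$, and therefore $hm<t\le3Cm$. Put $j:=\lceil t/b'\rceil$, so that $4m<j=O(m)$. Let
$n$ be the number with binary expansion
$$
1\,0^{j-|p|-1}\,1\,p\ .
$$
Then $2^j\le n<2^{j+1}$ and $n^{b'}\geq2^t$. Put $y_n:=y0^{n-|y|}$; this is unambiguous, since $n$
determines $p$ and $p$ determines $y$. Let $I$ be the set of all $n$ obtained in this way. It is
infinite, and item 1 holds by Hoeffding's inequality.

For item 2 let $F$ run in time $O(n^a)$, put $\delta:=2^{-\lceil\theta j\rceil}$, and suppose that
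$F_n(y_n)\geq\delta$. We shall find a cheaper description of $y$. The implied constants below may
depend on $F$ but not on $m$.

Let $\mu$ be the distribution of the output of $F(1^n)$, cut or padded to length $|y|$ and read as
a number. Then $\mu(y)\geq\delta$. At most $4/\delta$ numbers $y'\neq y$ have
$\mu(y')\geq\delta/4$, and the product of their distances from $y$ is at most $2^{4Cm/\delta}$. The
product of all primes up to $x$ is $2^{\Omega(x)}$, so some prime $r=O(m/\delta)$ divides none of
these distances.

Consider a machine that is given $p$, $j$, $|y|$, $r$ and $y\bmod r$. It recovers $n$ and $\delta$,
draws $j^2/\delta$ samples from $\mu$, discards those not congruent to $y$ modulo $r$, and outputs a
most frequent remaining one. The expected number of occurrences of $y$ is at least $j^2$. For each
of the fewer than $2^{Cm}$ other strings in its residue class it is at most $j^2/4$. By Chernoff's
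bound with threshold $j^2/2$, the machine outputs $y$ except with probability
$2^{Cm-\Omega(j^2)}<1/3$.

Its input can be coded by $s+2\log(1/\delta)+O(\log m)$ bits and, sorting the samples, it runs in
time $n^a\delta^{-1}m^{O(1)}$. So $y$ has an $(s',t')$-description with
$$
s'\le s+2\theta j+O(\log m)\ ,\qquad t'\le(a+\theta)j+O(\log m)\ .
$$
By (\ref{slack}), for large $m$
$$
Cs'+t'\ \le\ Cs+(a+(2C+1)\theta)j+O(\log m)\ <\ Cs+b'(j-1)\ <\ Cs+t\ .
$$
This contradicts minimality. Hence $F_n(y_n)<\delta\le(n/2)^{-\theta}$ for all large $n\in I$, and
we may take $\epsilon:=\theta/2$.

\qed

This gives the polynomial case of the question studied in \cite{IKS}.

\begin{corollary}\label{average}
Let $1\le a<b$. There are $\epsilon>0$, a language $L$ and a sampler $D$ with values in $\bits^n$
running in time $O(n^b)$ such that:
\begin{enumerate}
\item for every sampler $F$ with values in $\bits^n$ running in time $O(n^a)$, the algorithm that
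always rejects errs on $L$ with $F_n$-probability at most $n^{-\epsilon}$, for all large $n$,

\item every deterministic algorithm fails to decide $L$ with $D_n$-probability at least $1-1/n$,
for infinitely many $n$.
\end{enumerate}
\end{corollary}

\prf

Split the set $I$ from Theorem \ref{close} into infinite sets $I_0,I_1,\dots$. For $n\in I_e$ put
$y_n$ into $L$ iff the $e$-th algorithm does not accept it, and put nothing else into $L$.

\qed

In the proof of Theorem \ref{canonical} we do not control which descendant of a root lies in $I$,
and so we do not know the answer to the following.

\begin{problem}
Does Theorem \ref{optimal} for $K(n)=2^n$ hold with {\em all sufficiently large $n$} in place of
{\em infinitely many $n$}?
\end{problem}

\end{document}
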